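\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,dsfont,stmaryrd,fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mass}{\mathds{M}}
\newcommand{\en}{\mathds{E}}
\newcommand{\Haus}{\mathscr{H}}
\newcommand{\cost}{\mathcal{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sg}{\mathcal{S}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\boxhead}[1]{\par\medskip\fbox{\it #1}\par\nopagebreak\medskip}
\DeclareMathOperator{\sign}{sign}

\title{An exact convex relaxation of the multi-material transport problem for every subadditive cost}
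\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

{\footnotesize
{\sc Abstract.}
Marchese, Massaccesi and Tione proved that, under a sublinearity assumption on the cost, the discrete multi-material transport problem is equivalent to finitely many mass minimization problems for currents with coefficients in a lattice of a normed space. We prove such an equivalence for every even, increasing and subadditive cost. With our lattice the convex relaxation is exact, and every minimizer has a constant calibration. We also show that the original lattice and boundaries suffice if and only if the cost is fractionally subadditive. The main tool is a bound, independent of the dimension, for the number of branch points of a stationary network with weights in a discrete semigroup. For integer weights it answers a question of Gromov in every Euclidean space.
\par\medskip\noindent
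{\sc MSC (2020):} 49Q10, 49Q15, 49Q20, 53C22, 53C38, 90B10.
\par}

\section*{Introduction}

The subject of this paper is the discrete \emph{multi-material transport problem} (MMTP) of Marchese, Massaccesi and Tione \cite{MMT}. Integer amounts of $m$ goods are produced and requested at finitely many points of $\R^d$. A network that moves them is a rectifiable $1$-current $T=\llbracket\Sigma,\tau,\theta\rrbracket$ with prescribed boundary, whose multiplicity $\theta\in\Z^m$ records the flow of each good. One minimizes the energy
\[
\en(T):=\int_\Sigma\cost(\theta)\,d\Haus^1,
\]
where the cost $\cost$ is even, increasing and subadditive. For $m=1$ this is branched transport \cite{Gil,Xia,BW}. Diffuse data are treated in \cite{MMST}.

The energy is not convex, so it is hard to certify that a given network is optimal. A remedy is to enlarge the group of coefficients until the energy becomes a mass, for which calibrations are available. Marchese and Massaccesi did this for the Steiner and Gilbert--Steiner costs \cite{MM1,MM2}. The most general result we know is \cite[Theorem 2.4]{MMT}. There each of the $N$ transported units receives a label, and the MMTP is shown to be equivalent to finitely many mass minimization problems with coefficients in $\Z^N$, provided that $\cost$ is sublinear with respect to a monotone norm.

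That theorem has two limitations. First, its hypothesis excludes natural costs, such as the number $\lceil|\theta|/k\rceil$ of vehicles of capacity $k$, and even the sum of two Gilbert--Steiner costs. Second, the mass may decrease when real coefficients are allowed, and then no calibration exists. This happens for the Steiner problem on the vertices of a regular pentagon \cite{Bon,BO}; see \cite{CMMPT} for another example. The Lipschitz calibrations of \cite{LSW} always exist, but they certify the minimizers with real coefficients.

Our main result, Theorem \ref{main}, removes both limitations. For every cost we construct a normed lattice and a finite family of boundaries for which the equivalence holds, the convex relaxation is exact, and a constant calibration exists. As in \cite{MMT}, the construction does not depend on the positions of the sources and sinks. Our boundaries are indexed by combinatorial types of networks instead of permutations. This is related to the calibrations in families of Carioni and Pluda \cite{CP}, and to the groups attached to minimal networks by Pluda and Pozzetta \cite{PP}. The enlargement is necessary: Theorem \ref{t:label} shows that the formulation of \cite{MMT} works precisely for fractionally subadditive costs. Such a characterization was known only for $m=1$ \cite[Theorem 3.4]{MMT}.

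The main difficulty is to show that finitely many combinatorial types are enough (Theorem \ref{t:finite}), since minimizers may contain loops. We deduce this from a bound on the number of branch points of a stationary network (Theorem \ref{t:net}). For integer weights, the existence of such a bound is a question going back to Gromov, see \cite[\S3]{NP}. It was recently settled in the plane by Frolov et al.\ \cite{FGKN}, and in $\R^d$ for networks close to a line by Bosch \cite{Bosch}. We need arbitrary networks in $\R^d$, with real weights. Our bound also improves the growth in the total weight $s$ from $s^{O(s^2)}$ in those papers to $s^{O(s)}$.

The rank of our lattice is very large, and we make no claim about numerical efficiency. We do not know whether it can be bounded in terms of $N$ alone, independently of the cost.

\section{Notation and preliminaries}

We use the notation of \cite[\S1]{MMT}. A $1$-current with coefficients in $(\R^n,\|\cdot\|)$ is an $n$-tuple of classical currents, called its components. Its mass $\Mass$ is dual to the comass $\|\omega\|_c:=\sup\{\langle\omega(x);\tau,\theta\rangle: x\in\R^d,\ |\tau|\le1,\ \|\theta\|\le1\}$. An \emph{integral $\Z^n$-current} is one whose components are integral $1$-currents. We write it as $T=\llbracket\Sigma,\tau,\theta\rrbracket$, and then $\Mass(T)=\int_\Sigma\|\theta\|\,d\Haus^1$. The oriented segment from $a$ to $b$ is $\llbracket a,b\rrbracket$. A linear map $\pi$ between spaces of coefficients acts on currents and commutes with $\partial$.

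For $x,y\in\R^n$ we write $y\preceq x$ if $|y_j|\le|x_j|$ and $x_jy_j\ge0$ for all $j$. A norm is \emph{monotone} if $y\preceq x$ implies $\|y\|\le\|x\|$.

\subsection{Reduced currents}
By \cite[4.2.25]{Fe}, a classical integral $1$-current is a sum of finitely many simple Lipschitz arcs and countably many loops, and both the masses and the masses of the boundaries add up. In particular, overlapping curves have the same orientation almost everywhere. We call an integral $\Z^n$-current \emph{reduced} if each component has such a decomposition without loops. Discarding the loops of $T$ gives a reduced current with the same boundary and with multiplicity $\theta'\preceq\theta$.

\subsection{Calibrations}
A \emph{calibration} for $\llbracket\Sigma,\tau,\theta\rrbracket$ is a smooth closed form $\omega$ with $\|\omega\|_c\le1$ and $\langle\omega;\tau,\theta\rangle=\|\theta\|$ almost everywhere on $\Sigma$. We only need constant forms, which are differentials of linear maps. If $\omega$ is constant with $\|\omega\|_c\le 1$, and $Z$ is a current of finite mass with real coefficients and $\partial Z=\sum_\ell g_\ell\delta_{p_\ell}$, a cut-off argument gives
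\begin{equation}\label{e:stokes}
\sum_\ell\langle\omega;p_\ell,g_\ell\rangle=Z(\omega)\le\Mass(Z).
\end{equation}

\section{Multi-material transport problem}

\begin{defn}[Multi-material cost]
A \emph{multi-material cost} is a function $\cost:\Z^m\to[0,+\infty)$ such that
\begin{itemize}
\item[(i)] $\cost(-x)=\cost(x)$, and $\cost$ vanishes exactly at $0$;
\item[(ii)] $\cost(y)\le\cost(x)$ whenever $y\preceq x$;
\item[(iii)] $\cost(x+y)\le\cost(x)+\cost(y)$.
\end{itemize}
\end{defn}

Fix $\eta=(\eta_1,\dots,\eta_M)$, with $\eta_\ell\in\Z^m\setminus\{0\}$ and $\sum_\ell\eta_\ell=0$. Given distinct points $p_1,\dots,p_M\in\R^d$, the \emph{terminals}, set
\[
\B:=\sum_{\ell=1}^M\eta_\ell\delta_{p_\ell},\qquad N_i:=\frac12\sum_{\ell=1}^M|\eta_{\ell,i}|,\qquad N:=\sum_{i=1}^mN_i,\qquad Q:=\{x\in\Z^m:|x_i|\le N_i\ \forall i\}.
\]
\begin{itemize}
\item[MMTP:] Minimize $\en(T)$ over the integral $\Z^m$-currents $T$ with $\partial T=\B$.
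\end{itemize}
A solution exists by \cite[Theorem 2.3]{MMT}, and we denote the minimum by $\mm$. By (ii), discarding loops turns a solution into a reduced solution. A reduced competitor consists of $N$ arcs, and its multiplicity lies in $Q$.

\begin{defn}[Lifting]
A \emph{lifting} of $(\cost,\eta)$ consists of a norm on some $\R^K$, a linear map $\pi:\R^K\to\R^m$ and a finite set $\G\subset(\Z^K)^M$, such that
\begin{equation}\label{e:dom}
\pi(\xi)\in\Z^m\quad\text{and}\quad\cost(\pi(\xi))\le\|\xi\|\qquad\forall\,\xi\in\Z^K,
\end{equation}
and such that every $g=(g_1,\dots,g_M)\in\G$ satisfies $\sum_\ell g_\ell=0$ and $\pi(g_\ell)=\eta_\ell$ for all $\ell$.
\end{defn}

With $\B_g:=\sum_\ell g_\ell\delta_{p_\ell}$, a lifting defines a mass minimization problem.
\begin{itemize}
\item[MMP:] Minimize $\Mass(\bar T)$ over all $g\in\G$ and all integral $\Z^K$-currents $\bar T$ with $\partial\bar T=\B_g$.
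\end{itemize}

\begin{theorem}[Equivalence for every cost]\label{main}
For every multi-material cost $\cost$ and every $\eta$ there is a lifting such that the following hold, for every $d$ and every choice of the terminals in $\R^d$.
\begin{enumerate}
\item The minimum of the MMP is $\mm$. If $\bar T$ solves the MMP, then $\pi\bar T$ solves the MMTP, and every reduced solution of the MMTP is obtained in this way.
\item The convex problem of minimizing $\Mass(Z)$ over all currents $Z$ with coefficients in $\R^K$ whose boundary lies in the convex hull of $\{\B_g:g\in\G\}$ also has minimum $\mm$.
\item There is a constant form $\omega$ with $\|\omega\|_c\le1$ such that
\begin{equation}\label{e:cert}
\sum_{\ell=1}^M\langle\omega;p_\ell,g_\ell\rangle\ge\mm\qquad\forall\,g\in\G.
\end{equation}
It calibrates every solution of the MMP.
\end{enumerate}
\end{theorem}

\begin{remark}[Calibrations are necessary and sufficient]
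By \eqref{e:stokes} and (3), a competitor $\bar T$ solves the MMP if and only if some constant form of comass at most $1$ satisfies \eqref{e:cert} with $\Mass(\bar T)$ in place of $\mm$.
\end{remark}

We now recall the formulation of \cite{MMT}, assuming $N_i\ge1$ for all $i$. Split $\{1,\dots,N\}$ into $m$ groups of sizes $N_1,\dots,N_m$, let $i(j)$ be the group of $j$, and define $\pi_0:\R^N\to\R^m$ by $\pi_0(e_j):=e_{i(j)}$. Write $\B=\sum_je_{i(j)}(\delta_{D_j}-\delta_{P_j})$, where $P_j$ is a source and $D_j$ is a sink of the material $i(j)$. For a permutation $\sigma$ preserving each group, set
\[
\B_\sigma:=\sum_{j=1}^Ne_j\big(\delta_{D_{\sigma(j)}}-\delta_{P_j}\big).
\]
Given a norm on $\R^N$, the \emph{labelled MMP} asks for the least mass of an integral $\Z^N$-current whose boundary is some $\B_\sigma$. A \emph{labelling} of a reduced competitor $T$ is a $\Z^N$-current whose components are the $N$ arcs of a decomposition of $T$, the $j$-th being an arc of the material $i(j)$ that starts at $P_j$. We call $z\in\{-1,0,1\}^N$ \emph{coherent} if, within each group, its non-zero entries have the same sign.

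The extra hypothesis in \cite[Theorem 2.4]{MMT} is
\begin{itemize}
\item[(iii$'$)] for some monotone norm $\|\cdot\|_\star$ one has $\cost(x)/\|x\|_\star\le\cost(y)/\|y\|_\star$ whenever $0\ne y\preceq x$.
\end{itemize}
We replace it by \emph{fractional subadditivity}, a notion familiar for set functions \cite{Feige}:
\begin{itemize}
\item[(iii$''$)] if $x\in Q$ and $x=\sum_kt_ky^k$, with real $t_k\ge0$ and integer vectors $y^k\preceq x$, then $\cost(x)\le\sum_kt_k\cost(y^k)$.
\end{itemize}
Multiplying $\|x\|_\star\le\sum_k t_k\|y^k\|_\star$ by $\cost(x)/\|x\|_\star$ shows that (iii$'$) implies (iii$''$). The converse fails for $m\ge2$, see Section \ref{s:ex}.

\begin{theorem}[Exact range of the labelled problem]\label{t:label}
Let $\cost$ be a multi-material cost, and fix $d$ and $N_1,\dots,N_m\ge1$. The following are equivalent.
\begin{itemize}
\item[(a)] $\cost$ satisfies {\rm(iii$''$)}.
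\item[(b)] There is a monotone norm on $\R^N$ such that
\begin{equation}\label{e:norm}
\|z\|=\cost(\pi_0z)\qquad\text{for every coherent }z.
\end{equation}
\item[(c)] There is a norm on $\R^N$ for which the MMTP and the labelled MMP have the same minimum, for every boundary in $\R^d$ with totals $N_1,\dots,N_m$.
\end{itemize}
For a norm as in {\rm(b)}, every labelling of a reduced solution of the MMTP solves the labelled MMP. Conversely, discarding the loops of a solution of the labelled MMP and applying $\pi_0$ gives a solution of the MMTP.
\end{theorem}

When (iii$''$) fails, the correspondence between solutions may be false even if the norm is allowed to depend on the terminals (Proposition \ref{p:counter}). Theorem \ref{main} rests on the following structure result.

\begin{theorem}[Bounded complexity of minimizers]\label{t:finite}
There is $\Lambda=\Lambda(\cost,\eta)$ such that, for every $d$ and every choice of the terminals, every solution of the MMTP is supported on a graph with at most $\Lambda$ vertices and at most $\Lambda$ straight edges. The terminals are vertices, and the multiplicity is constant on each edge.
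\end{theorem}

\section{Equivalence between MMTP and MMP}

We first deduce Theorem \ref{main} from Theorem \ref{t:finite}, whose proof is postponed to Section \ref{s:prop}.

\begin{proof}[Proof of Theorem \ref{main}]
{\bf Step 1: patterns.} A \emph{pattern} $H$ is a directed graph with vertex set $\{1,\dots,n\}$, where $M\le n\le\Lambda$, and with a set $E$ of at most $\Lambda$ edges. Each edge $e$ goes from $e^-$ to $e^+$ and carries a multiplicity $\theta_e\in Q\setminus\{0\}$. Define $\pi_H:\R^E\to\R^m$ and $b_v\in\Z^E$ by
\[
\pi_H(a):=\sum_ea_e\theta_e,\qquad b_v:=\sum_{e^+=v}e-\sum_{e^-=v}e.
\]
We require Kirchhoff's law: $\pi_H(b_v)=\eta_v$ for $v\le M$, and $\pi_H(b_v)=0$ for $v>M$. There are finitely many patterns.

A \emph{placement} of $H$ is a choice of points $x_v\in\R^d$ with $x_\ell=p_\ell$ for $\ell\le M$. It defines the competitor $T_{H,x}:=\sum_e\theta_e\llbracket x_{e^-},x_{e^+}\rrbracket$. By (iii),
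\begin{equation}\label{e:LH}
\mm\le\en(T_{H,x})\le L_H(x):=\sum_e\cost(\theta_e)\,|x_{e^+}-x_{e^-}|.
\end{equation}
By Theorem \ref{t:finite}, every reduced solution equals $T_{H,x}$ for some $H$ and $x$ with $L_H(x)=\mm$.

\medskip
{\bf Step 2: the lifting.} Let $X_H$ be the quotient of $\R^E$ by the span of $\{b_v:v>M\}$. This subspace is rational, so the image of $\Z^E$ is a lattice of full rank in $X_H$. The map $\pi_H$ passes to the quotient. We use the quotient norm
\[
\|[a]\|_H:=\min_u\sum_e\cost(\theta_e)\,|a_e+u(e^+)-u(e^-)|,
\]
where $u$ ranges over the real functions on the vertices that vanish on $\{1,\dots,M\}$. We claim that
\begin{equation}\label{e:round}
\cost(\pi_H(a))\le\|[a]\|_H\qquad\forall\,a\in\Z^E.
\end{equation}
We use the threshold rounding from the theory of minimum cuts. Let $u$ be optimal. For $t\in[0,1)$ set $u_t:=\lfloor u+t\rfloor$ and $a^t_e:=a_e+u_t(e^+)-u_t(e^-)$. Since $u_t$ vanishes on $\{1,\dots,M\}$, we have $\pi_H(a^t)=\pi_H(a)$. Hence (i) and (iii) give
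\[
\cost(\pi_H(a))\le\sum_e\cost(\theta_e)\,|a^t_e|.
\]
As $t$ varies, $a_e^t$ takes at most two values, which are consecutive integers, and its mean is $a_e+u(e^+)-u(e^-)$. Therefore the mean of $|a_e^t|$ is $|a_e+u(e^+)-u(e^-)|$. Integrating in $t$ proves \eqref{e:round}.

Let $\R^K:=\bigoplus_HX_H$, with the basis chosen so that the sum of the lattices is $\Z^K$. Set
\[
\|\xi\|:=\sum_H\|\xi_H\|_H,\qquad\pi(\xi):=\sum_H\pi_H(\xi_H).
\]
Then \eqref{e:dom} follows from \eqref{e:round} and (iii). For each $H$ let $g^H:=([b_1],\dots,[b_M])$, viewed in the summand $X_H$, and let $\G$ be the set of all $g^H$. Since $\sum_vb_v=0$, this is a lifting. It depends only on $\cost$ and $\eta$.

\medskip
{\bf Step 3: the calibration.} Fix the terminals and a pattern $H$. The function $L_H$ is a norm on $(\R^d)^E$ evaluated on an affine subspace, so it is minimized by some placement $x$. The optimality condition for this convex problem gives vectors $f_e\in\R^d$ with
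\[
|f_e|\le\cost(\theta_e),\qquad\langle f_e;x_{e^+}-x_{e^-}\rangle=\cost(\theta_e)|x_{e^+}-x_{e^-}|,\qquad\sum_e(b_v)_ef_e=0\quad\forall\,v>M.
\]
By the third condition, $\langle\omega_H;\tau,[a]\rangle:=\sum_ea_e\langle f_e;\tau\rangle$ is well defined on $X_H$. By the first, its comass is at most $1$. By the second and \eqref{e:LH},
\[
\sum_{\ell=1}^M\langle\omega_H;p_\ell,[b_\ell]\rangle=\sum_{v=1}^n\sum_e(b_v)_e\langle f_e;x_v\rangle=L_H(x)\ge\mm.
\]
Thus $\omega:=\bigoplus_H\omega_H$ has comass at most $1$ and satisfies \eqref{e:cert}. By \eqref{e:stokes}, every competitor for the convex problem in (2) has mass at least $\mm$.

\medskip
{\bf Step 4: conclusion.} Let $T=T_{H,x}$ be a reduced solution, with $L_H(x)=\mm$. The integral $\Z^K$-current
\[
\bar T:=\sum_e[e]\,\llbracket x_{e^-},x_{e^+}\rrbracket
\]
has boundary $\sum_v[b_v]\delta_{x_v}=\B_{g^H}$, and $\pi\bar T=T$. Since $\|[e]\|_H\le\cost(\theta_e)$, its mass is at most $\mm$. By Step 3, it solves both the MMP and the convex problem, and both minima equal $\mm$.

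Conversely, let $\bar T$ be any solution of the MMP. Then $\partial(\pi\bar T)=\B$, and $\en(\pi\bar T)\le\Mass(\bar T)=\mm$ by \eqref{e:dom}. So $\pi\bar T$ solves the MMTP. Finally $\mm\le\bar T(\omega)\le\Mass(\bar T)=\mm$, which forces $\omega$ to calibrate $\bar T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:label}]
{\bf Step 1: (a) implies (b).} Let $x\in Q\setminus\{0\}$. By (iii$''$) and linear programming duality there is $\lambda^x\in\R^m$ with
\[
\langle\lambda^x;x\rangle=\cost(x),\qquad\langle\lambda^x;y\rangle\le\cost(y)\quad\text{for all integer }y\preceq x.
\]
We may take $\lambda^{-x}=-\lambda^x$. If $x_i\ne0$, testing with $y=x-\sign(x_i)e_i$ and using (ii) gives $\lambda^x_i\sign(x_i)\ge0$. Define
\[
\|\xi\|:=\max_{z\ne0\text{ coherent}}\ \sum_{j=1}^N\big|\lambda^{\pi_0z}_{i(j)}\big|\,\max\{z_j\xi_j,0\}.
\]
This function is even, convex, positively homogeneous and monotone. The choices $z=\pm e_j$ give $\|\xi\|\ge\cost(e_{i(j)})|\xi_j|$, so it is a norm.

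Let $\xi$ be coherent. Given $z$, let $z'$ agree with $z$ where $z_j=\xi_j$ and vanish elsewhere. Then $\pi_0z'\preceq\pi_0z$ and $\pi_0z'\preceq\pi_0\xi$. The sum corresponding to $z$ therefore equals
\[
\langle\lambda^{\pi_0z};\pi_0z'\rangle\le\cost(\pi_0z')\le\cost(\pi_0\xi),
\]
with equality for $z=\xi$. This proves \eqref{e:norm}.

\medskip
{\bf Step 2: (b) implies (c) and the last assertions.} We follow \cite[\S3]{MMT}. A labelling of a reduced competitor $T$ has boundary $\B_\sigma$ for some $\sigma$. Its multiplicity is coherent, so its mass is $\en(T)$.

Conversely, discard the loops of a competitor for the labelled MMP. The mass does not increase, and the multiplicity $\xi$ now lies in $\{-1,0,1\}^N$. Cancelling opposite entries within each group gives a coherent $z\preceq\xi$ with $\pi_0z=\pi_0\xi$. Hence $\cost(\pi_0\xi)=\|z\|\le\|\xi\|$. Applying $\pi_0$ thus gives a competitor for the MMTP whose energy is at most the original mass.

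\medskip
{\bf Step 3: (c) implies (a).} Both minima are Lipschitz functions of $(P_j,D_j)_j\in(\R^d)^{2N}$, because a boundary point can be moved by adding a segment. They agree when the $2N$ points are distinct, hence always.

Let $z$ be coherent and let $u$ be a unit vector. Take $(P_j,D_j)=(0,u)$ if $z_j=1$, and $(P_j,D_j)=(u,0)$ if $z_j=-1$. If $z_j=0$, take $P_j=D_j$, choosing these points very far from each other and from $0$ and $u$. Then $\B=(\pi_0z)(\delta_u-\delta_0)$. Slicing with hyperplanes orthogonal to $u$ and using (iii) shows that $\mm=\cost(\pi_0z)$.

If $\sigma$ moves an index $j$ with $z_j=0$, then the $j$-th component of any competitor joins two distant points, so the mass exceeds $\|z\|$. For every other $\sigma$ we have $\B_\sigma=z(\delta_u-\delta_0)$, and the least mass is $\|z\|$ by \eqref{e:stokes}. Hence the norm satisfies \eqref{e:norm}.

Now let $x=\sum_kt_ky^k$ be as in (iii$''$), and choose a coherent $z$ with $\pi_0z=x$. Let $\xi^k$ be the average of all coherent $z'\preceq z$ with $\pi_0z'=y^k$. Then $\|\xi^k\|\le\cost(y^k)$. Moreover $\xi^k_j=z_j\,y^k_{i(j)}/x_{i(j)}$ if $z_j\ne0$, and $\xi_j^k=0$ otherwise. So $z=\sum_kt_k\xi^k$, and $\cost(x)=\|z\|\le\sum_kt_k\cost(y^k)$.
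\end{proof}

\begin{remark}[More boundaries are needed]
Step 3 is unchanged if $\R^N$ is embedded in a larger normed space and the boundaries $\B_\sigma$ are kept. So, without (iii$''$), extra coordinates alone do not help. Nor can the set $\G$ in Theorem \ref{main} be a singleton in general. Take $m=1$ and $\eta=(1,1,-1,-1)$, and suppose $\G=\{g\}$. Collapsing the terminals onto two points gives $\|\sum_{\ell\in I}g_\ell\|=\cost(\sum_{\ell\in I}\eta_\ell)$ for every $I$. This forces $g_1=g_2=-g_3=-g_4$, hence $\cost(2)=2\cost(1)$.
\end{remark}

\section{Properties of minimizers}\label{s:prop}

\begin{defn}[Net]
A \emph{net} $\Gamma$ in $\R^d$ consists of finitely many vertices, each with a position in $\R^d$, finitely many \emph{edges}, which are non-degenerate segments joining two vertices, and finitely many \emph{legs}, which are half-lines issuing from a vertex. Edges and legs carry positive weights $w$. Every vertex is \emph{balanced}: $\sum w\tau=0$, where $\tau$ runs over the unit directions of the edges and legs leaving it. The \emph{size} of $\Gamma$ is the total weight of its legs. A \emph{branch point} is a vertex at which the directions $\tau$ do not all lie on one line.
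\end{defn}

A net need not be embedded. Crossings are not vertices, and connectedness always refers to the abstract graph. For a set $U$ of vertices, $\Gamma_U$ is the net obtained by deleting the other vertices and prolonging each edge that leaves $U$ to a leg. Its branch points are those of $\Gamma$ that belong to $U$.

\begin{theorem}[Number of branch points]\label{t:net}
Let $s\ge1$, and let $\Sg\subset[0,+\infty)$ contain $0$ and be closed under addition. Assume that
\begin{equation}\label{e:gap}
b-a\ge1\qquad\text{whenever }a,b\in\Sg,\ a<b,\ a\le s.
\end{equation}
Then every net in $\R^d$ with weights in $\Sg$ and size at most $s$ has at most $s^{15s}$ branch points.
\end{theorem}

We first show how this implies the bound for minimizers.

\begin{proof}[Proof of Theorem \ref{t:finite}]
Let $T$ be a reduced solution, and let $\Sigma$ be the union of its $N$ arcs. Almost everywhere on $\Sigma$, the weight $w:=\cost(\theta)$ belongs to the finite set $W:=\cost(Q\setminus\{0\})$. Let $\Sg$ be the set of finite sums of elements of $W$, including $0$. Bounded subsets of $\Sg$ are finite.

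\medskip
{\bf Step 1: $\Sigma$ is a finite graph.} The argument is in the spirit of Allard and Almgren \cite{AA}; we give it in order to cover the terminals. Fix $p\in\Sigma$ and take it as the origin. Let $\mu$ be the measure $w\Haus^1$ on $\Sigma$, and let $\alpha\in[0,\pi/2]$ be the angle between $x$ and the tangent line at $x$. Set
\[
\Theta(r):=\frac{\mu(B_r)}r,\qquad n(r):=\sum_{\Sigma\cap\partial B_r}w.
\]
The flow of a radial field $\varphi(|x|)x$ with small support fixes all terminals, so the corresponding first variation of $\en$ vanishes. The usual computation \cite[\S17]{Si} and the coarea formula give, for almost every small $r$ and all small $r_1<r_2$,
\begin{equation}\label{e:mono}
\Theta(r)=\sum_{\Sigma\cap\partial B_r}w\cos\alpha,\qquad\Theta(r_2)-\Theta(r_1)=\int_{B_{r_2}\setminus B_{r_1}}\frac{\sin^2\alpha}{|x|}\,d\mu.
\end{equation}
Thus $\Theta$ is non-decreasing and $\Theta\le n$. The coarea formula also gives $n(r)\in\Sg$ for almost every $r$, and $\int_0^rn\le r\Theta(r)$.

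Choose $r$ so small that $\Sg$ does not meet $(\Theta(0^+),\Theta(r)]$. For a set of $\rho<r$ of positive measure we have $n(\rho)\le\Theta(r)$, hence $\Theta(\rho)\le n(\rho)\le\Theta(0^+)$. For such a $\rho$, \eqref{e:mono} gives $\alpha=0$ almost everywhere in $B_\rho$. So $x/|x|$ is constant along each subarc contained in $B_\rho\setminus\{0\}$. The $N$ arcs are simple and have no endpoints there. Hence $\Sigma\cap B_\rho$ is a union of at most $2N$ radii.

By compactness, $\Sigma$ is a finite graph with straight edges. Its vertices are the terminals and the points near which $\Sigma$ is not a line. Each vertex has degree at most $2N$, and $\theta$ is constant on each edge. By first variation, each non-terminal vertex is balanced, and therefore its edges are not all on one line.

\medskip
{\bf Step 2: counting.} Delete the terminals, and prolong to a leg each edge joining a non-terminal vertex to a terminal. We get a net of size at most $s_0:=2NM\max W$, all of whose vertices are branch points. There is $\delta>0$, depending only on $W$ and $s_0$, such that $\Sg/\delta$ satisfies \eqref{e:gap} with $s:=s_0/\delta$. By Theorem \ref{t:net}, the graph $\Sigma$ has at most $M+s^{15s}$ vertices, and hence at most $\Lambda:=N(M+s^{15s})$ edges.

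Finally, let $T$ be any solution and let $T'$ be obtained by discarding its loops. Since $\theta'\preceq\theta$ and $\en(T')=\en(T)$, we have $\cost(\theta')=\cost(\theta)$ almost everywhere. So $T$ is supported on the graph of $T'$. Its multiplicity is constant on each edge by the constancy theorem.
\end{proof}

We turn to Theorem \ref{t:net}. Let $\Gamma$ be a net of size exactly $s$, with weights in a set $\Sg$ satisfying \eqref{e:gap}. All weights are then at least $1$.

Fix a centre $p$ and define $\mu,\alpha,\Theta,n$ as above, counting overlaps with multiplicity. We write $n_p$ when the centre matters. All but finitely many radii are \emph{regular}, meaning that the sphere contains no vertex and is transversal to $\Gamma$. The length of a segment is the increment of $\langle\tau;x\rangle$ along it, and the contributions of the vertices cancel by balancing. This gives the first identity in \eqref{e:mono} at regular radii. The second follows from
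\[
\frac{d}{dr}\mu(B_r)=\sum_{\Gamma\cap\partial B_r}\frac{w}{\cos\alpha}\ge n(r).
\]
For large $r$ we have $n(r)=s$, and $\Theta(r)\to s$ as $r\to\infty$. A branch point has at least three edges or legs. Hence
\begin{equation}\label{e:dens}
\mu(B_r(p))\le sr\quad\text{for all }p,\qquad\mu(B_r(q))\ge3r\quad\text{for all branch points }q.
\end{equation}
Similarly, at most $s/3$ branch points share a position. In particular there are none if $s<3$, so from now on $s\ge3$.

Call a set $U$ of vertices \emph{light} if $\Gamma_U$ has size less than $s$, and hence at most $s-1$. We will prove that
\begin{equation}\label{e:cover}
\text{the branch points of $\Gamma$ are covered by at most $s^{15}$ sets, each light or a singleton.}
\end{equation}

We begin with nets that are almost parallel to a line. For integer weights this case was treated by Bosch \cite{Bosch}, and Step 1 below adapts his argument. The counting in Steps 2 and 3 uses a monotone quantity.

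\begin{lem}[Almost parallel nets]\label{l:flat}
Suppose that the legs of $\Gamma$ are divided into outgoing and incoming ones, each class having total weight $s/2$. Let $F:=\sum w\tau$ over the outgoing legs, and suppose that $\kappa:=s/2-|F|\le1/(4s^2)$. Then \eqref{e:cover} holds.
\end{lem}

\begin{proof}
{\bf Step 1: conservation of the weight.} Choose coordinates $x=(t,y)\in\R\times\R^{d-1}$ with $F=|F|e_1$, and write $\tau=(\tau_1,\tau')$. Orient the incoming legs towards their vertices. By balancing, they also satisfy $\sum w\tau=F$. So $\sum w(1-\tau_1)=\kappa$ over each class. Since $|\tau'|^2\le2(1-\tau_1)$, the Cauchy--Schwarz inequality gives
\[
\sum_{\rm legs}w|\tau'|\le2\sqrt{s\kappa}.
\]
Consider an edge with $\tau'\ne0$, and let $u:=(0,\tau'/|\tau'|)$. Take a hyperplane $\{\langle u;x\rangle=a\}$ that separates its endpoints and contains no vertex. Sum the balancing conditions over the vertices with $\langle u;x\rangle<a$, and multiply by $u$. Every edge crossing the hyperplane contributes positively, and these contributions are compensated by legs. Hence $|\tau'|\le2\sqrt{s\kappa}$. We can therefore orient all edges so that, on every edge and leg, $\tau_1\ge1-4s\kappa\ge1-1/s$.

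Let $\Gamma^t$ be the slice of $\Gamma$ at height $t$, and call $t$ regular if $\Gamma^t$ contains no vertex. For regular $t$, balancing gives $\sum_{\Gamma^t}w\tau=F$. The total weight of $\Gamma^t$ thus lies between $s/2-\kappa$ and $(s/2)/(1-1/s)<s/2+1$. By \eqref{e:gap} it equals $s/2$, and so
\[
\sum_{\Gamma^t}w(1-\tau_1)=\kappa.
\]
It follows that the weights entering and leaving a vertex differ by at most $\kappa$. By \eqref{e:gap} they are equal.

Set $\varepsilon:=\sqrt{2\kappa}<1/4$. On every edge and leg we now have $|\tau-e_1|\le\varepsilon$ and $\tau_1\ge1/2$, so the slope $|\tau'|/\tau_1$ is at most $2\varepsilon$. If $\kappa=0$ there are no branch points, so assume $\kappa>0$.

Consider the part of $\Gamma$ in a slab or half-space bounded by regular heights. Each of its components has a cross-section of constant weight, and these weights sum to $s/2$. Therefore:
\begin{itemize}
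\item[$(*)$] if this part is disconnected, it has at most $s/2$ components, and the vertices of each form a light set.
\end{itemize}

\medskip
{\bf Step 2: the two ends are disconnected.} The point $2F/s$ is the barycentre of the directions of the outgoing legs, and
\[
\sum w\Big|\tau-\frac{2F}s\Big|^2=\frac s2-\frac{2|F|^2}s\ge\kappa.
\]
So these directions form a set of diameter at least $\sqrt{2\kappa/s}=\varepsilon/\sqrt s$. The same holds for the incoming legs. In particular the diameter of $\Gamma^t$, which is continuous in $t$, tends to infinity as $|t|\to\infty$. Let $h$ be its minimum. Translate so that the minimum is attained at $t=0$ and $0\in\Gamma^0$. Set $\rho:=h/\varepsilon$ and, for regular $t>0$,
\[
A(t):=\sum_{\Gamma^t}w\big(|x|-\langle\tau;x\rangle\big)=\frac12\sum_{\Gamma^t}w\,|x|\,\Big|\tau-\frac x{|x|}\Big|^2.
\]
Each term is non-increasing along its edge or leg. The sum does not jump at a vertex, because both $\sum w$ and $\sum w\tau$ are conserved. Hence $A$ is non-increasing.

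For $t>\rho$, following the net backwards to $\Gamma^0$ gives $|y|\le h+2\varepsilon t\le3\varepsilon t$ on $\Gamma^t$. Then $|x|\le2t$ and $|\tau-x/|x||\le4\varepsilon$, so $A(t)\le8s\varepsilon^2t$. Letting $t\downarrow\rho$ and using monotonicity, we obtain
\begin{equation}\label{e:A}
A(t)\le8s\varepsilon^2\rho\qquad\text{for all regular }t>\rho.
\end{equation}
If $\rho=0$, all edges and legs are radial for $t>0$, and by symmetry for $t<0$. All branch points then lie at the origin, and \eqref{e:cover} holds. Assume $\rho>0$, and set $R:=150s^3$. By \eqref{e:A}, the projection $x\mapsto x/|x|$ maps $\Gamma\cap\{t\ge R\rho\}$ to a set of length at most
\[
\int_{R\rho}^\infty\frac2t\sum_{\Gamma^t}w\Big|\tau-\frac x{|x|}\Big|\,dt\le\int_{R\rho}^\infty\frac2t\sqrt{\frac{sA(t)}t}\,dt\le\frac{12s\varepsilon}{\sqrt R}<\frac\varepsilon{\sqrt s}.
\]
The closure of the image of any half-space part $\Gamma\cap\{t\ge t'\}$ contains the directions of all outgoing legs. So this part is disconnected for every $t'\ge R\rho$. Symmetrically, $\Gamma\cap\{t\le-t'\}$ is disconnected.

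\medskip
{\bf Step 3: thin slabs are disconnected.} In a slab of width less than $\rho/s$, the projection of $\Gamma$ to the $y$-space has length less than $(s/2)(2\varepsilon)(\rho/s)=h$. This projection has diameter at least $h$, so that part of $\Gamma$ is disconnected.

Cover $[-R\rho,R\rho]$ by at most $2Rs+1$ consecutive slabs of this kind, with regular boundaries. Apply $(*)$ to these slabs and to the two remaining half-spaces. The vertices are covered by at most $(300s^4+3)s/2\le s^{15}$ light sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:net}]
\boxhead{General strategy}

It is enough to prove \eqref{e:cover} for nets of size exactly $s\ge3$. Indeed, induction on $\lfloor s\rfloor$ then bounds the number of branch points by $s^{15}(s-1)^{15(s-1)}\le s^{15s}$. We will find a ball whose interior is covered by few light sets, and outside of which the net is almost a cone.

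For a branch point $q$, let $\rho(q)$ be the supremum of the regular radii $r$ with $n_q(r)<s$, or $0$ if there are none. This number is finite. Choose a branch point $p$ minimizing it, take $p$ as the origin, and write $\rho:=\rho(p)$. For $r>\rho$ we have $\frac d{dr}\mu(B_r)\ge n(r)\ge s$. So $sr-\mu(B_r)$ is non-increasing on $[\rho,\infty)$, and it takes values in $[0,s\rho]$ there. Consequently
\begin{equation}\label{e:decay}
s-\Theta(r)\le\frac{s\rho}r\quad\text{for }r>\rho,\qquad\int_\rho^\infty(n(r)-s)\,dr\le s\rho.
\end{equation}
If $\rho=0$, then $\Theta\equiv s$ and $\alpha\equiv0$. All branch points then lie at the origin, and \eqref{e:cover} holds. Assume $\rho>0$, and set
\[
R:=100s^8,\qquad\gamma:=\frac{5s}{\sqrt R}=\frac1{2s^3}.
\]

\boxhead{The interior}

Take a maximal family $\mathcal F$ of branch points in $B_{2R\rho}$ with mutual distances at least $\rho/2$. The balls $B_{\rho/4}(q)$, $q\in\mathcal F$, are disjoint and contained in $B_{3R\rho}$. By \eqref{e:dens}, $\#\mathcal F\le4sR$.

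Since $\rho(q)\ge\rho$, each $q\in\mathcal F$ has a regular radius $r_q>\rho/2$ with $n_q(r_q)<s$. The vertices in $B_{r_q}(q)$ form a light set. By maximality, these at most $400s^9$ sets cover the branch points in $B_{2R\rho}$.

\boxhead{The exterior is almost a cone}

By \eqref{e:gap}, \eqref{e:decay} and $R>s$, there is a regular $r\in(R\rho,2R\rho)$ with $n(r)=s$. Orient $\tau$ outwards at the points of $\Gamma\cap\partial B_r$. By \eqref{e:mono} and \eqref{e:decay},
\begin{equation}\label{e:radial}
\sum_{\Gamma\cap\partial B_r}w\Big|\tau-\frac x{|x|}\Big|\le\sqrt{2s\,(s-\Theta(r))}\le s\sqrt{2/R}\le\gamma.
\end{equation}
Let $r_j:=2^jr$. On $B_{r_{j+1}}\setminus B_{r_j}$, the integral of $\sin^2\alpha/|x|$ with respect to $\mu$ is at most $s\rho/r_j$, by \eqref{e:mono} and \eqref{e:decay}. That of $1/|x|$ is at most $2s$, by \eqref{e:dens}. By Cauchy--Schwarz, the projection $x\mapsto x/|x|$ maps $\Gamma\setminus B_r$ to a set of length at most
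\begin{equation}\label{e:angle}
\int_{\R^d\setminus B_r}\frac{\sin\alpha}{|x|}\,d\mu\le\sum_{j\ge0}s\sqrt{\frac{2\rho}{r_j}}\le\frac{5s}{\sqrt R}=\gamma.
\end{equation}

Let $X$ be a component of $\Gamma\setminus B_r$. Let $a$ be the total weight of $X\cap\partial B_r$, and let $b$ be the total weight of the legs whose unbounded end lies in $X$. Both belong to $\Sg\cap[0,s]$. By balancing, the sums of $w\tau$ over these two sets equal the same vector $F$. Let $u$ be a point in the projection of $X$. By \eqref{e:radial} and \eqref{e:angle},
\[
|F-au|\le(a+1)\gamma,\qquad|F-bu|\le b\gamma.
\]
Hence $|a-b|\le3s\gamma<1$, and $a=b$ by \eqref{e:gap}. If $U$ is the set of vertices of $X$, the size of $\Gamma_U$ is therefore at most $a+b=2b$.

\boxhead{Conclusion}

Suppose first that $2b<s$ for every component. Components with $b=0$ contain no branch points, and there are at most $s$ others. Together with the interior, we have covered the branch points by at most $400s^9+s\le s^{15}$ light sets.

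Suppose instead that $2b\ge s$ for some component $X$. Call outgoing the legs ending in $X$, and incoming all the others. The sum of $w\tau$ over all legs, oriented towards infinity, is zero. Therefore
\[
b\ge s-b\ge|F|\ge b-b\gamma>b-1.
\]
By \eqref{e:gap}, $b=s-b=s/2$. Moreover $s/2-|F|\le s\gamma/2=1/(4s^2)$. So Lemma \ref{l:flat} applies and gives \eqref{e:cover}.
\end{proof}

For $\Sg=\{0,1,2,\dots\}$ we obtain the answer to Gromov's question, and the Euclidean case of \cite[Conjecture 2]{Bosch}.

\begin{cor}[Geodesic nets]
Let $d\ge2$, and consider embedded graphs with straight edges and positive integer weights.
\begin{enumerate}
\item Suppose that a finite graph in $\R^d$ is balanced except at $k\ge1$ vertices, and that the lengths of the vectors $\sum w\tau$ at these vertices add up to $I$. Then it has at most $s^{15s}$ balanced vertices of degree at least $3$, where $s=I+2k$.
\item A locally finite balanced graph in $B_1\subset\R^d$, of weighted length at most $L$ with $L\ge1$, has at most $(2L)^{30L}$ vertices of degree at least $3$ in $B_{1/2}$.
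\end{enumerate}
\end{cor}

\begin{proof}
(1) A vector of length $a$ is a sum of at most $a+2$ unit vectors. So we can balance the $k$ vertices by adding at most $I+2k$ legs of weight $1$.

(2) Choose a regular $r\in(1/2,1)$ with $n(r)\le2L$, and apply Theorem \ref{t:net} to $\Gamma_U$, where $U$ is the set of vertices in $B_r$.
\end{proof}

\section{Examples}\label{s:ex}

\subsection{Examples of costs}
\begin{itemize}
\item[(1)] \emph{Sums and maxima of concave costs.} Let $a_i\ge0$, and let $\varphi$ be concave and non-decreasing with $\varphi(0)=0$. Since $\varphi(t)/t$ is non-increasing, $x\mapsto\varphi(\sum_ia_i|x_i|)$ satisfies (iii$''$). This property is preserved by sums and maxima, so Theorem \ref{t:label} covers all costs built in this way.

\item[(2)] \emph{Failure of {\rm(iii$'$)}.} The cost $|x_1|^\alpha+|x_2|^\alpha$, with $0<\alpha<1$, is of the previous kind. It violates (iii$'$) already for $N_1=N_2=2$. Indeed, comparing $(2,1)$ with $(2,0)$ gives $\|(2,1)\|_\star\ge(2+2^{1-\alpha})\|e_1\|_\star$. Hence $\|e_2\|_\star>\|e_1\|_\star$, and by symmetry the reverse inequality holds too. For such sums a norm was found by hand in \cite[\S5]{MMT}.

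\item[(3)] \emph{Capacity costs.} For an integer $k\ge2$, the cost $\lceil|x|/k\rceil$ violates (iii$''$) as soon as $N>k$, because $\cost(k+1)=2>\frac{k+1}k\cost(k)$. So no norm makes the labelled MMP equivalent to the MMTP for all positions of the terminals, while Theorem \ref{main} applies.
\end{itemize}

\subsection{A boundary for which no norm works}
Let $m=1$ and $c:=7/4$. Set $\cost(0)=0$, $\cost(\pm1)=\cost(\pm2)=1$ and $\cost(x)=c$ for $|x|\ge3$. This is a multi-material cost. Let $p_1,p_2,p_3$ form an equilateral triangle inscribed in the unit circle of $\R^2\times\{0\}\subset\R^3$. Let $p_4:=(0,0,13)$ and $\B:=3\delta_{p_4}-\delta_{p_1}-\delta_{p_2}-\delta_{p_3}$.

\begin{prop}\label{p:counter}
For every norm on $\R^3$ there is a reduced solution of this MMTP none of whose labellings solves the labelled MMP.
\end{prop}

\begin{proof}
Joining the four terminals to the origin shows that $\mm\le3+13c<26$. By Theorem \ref{t:finite}, a solution is a finite graph. Orient its edges along the flow and subtract directed cycles until none is left. We get a solution $T$ which is the sum of three directed paths from $p_1,p_2,p_3$ to $p_4$. Let $q$ be their first common point, and split $T=T^-+T^+$ at $q$. The two parts meet only at $q$.

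The part $T^-$ has no edge of multiplicity $3$, so its energy is the length of its support. Since $c<2$, slicing shows that $3\llbracket q,p_4\rrbracket$ is the only minimizer for its own boundary, so it equals $T^+$. If $q=p_4$, almost every horizontal plane between the sources and the sink meets at least two edges, and $\en(T)\ge26$. If $q$ is a source, then $\en(T^+)>13c$ and $\en(T^-)\ge3$, the length of the Steiner tree of the triangle. Both cases are impossible, so $q$ is not a terminal.

In the support of $T^-$, no vertex other than $q$ separates the sources from $q$. By Menger's theorem, this support contains two paths from distinct sources to $q$ that meet only at $q$. Attach the third source to them by an arc in the support. The flow towards $q$ on the resulting tree has multiplicity at most $2$. By minimality, this tree is the whole support of $T^-$. Hence $T$ has only one labelling.

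Suppose that three edges of multiplicity $1$ enter $q$. By balancing, their directions have non-zero sum, so two of them form an angle smaller than $2\pi/3$. Merging those two just before $q$ would lower the energy. Therefore $q$ has exactly three edges, with multiplicities $1,2,3$. Their outgoing directions satisfy $u_1+u_2+cu_3=0$, and $u_1,u_2$ are linearly independent because $0<c<2$.

In the labelling, these edges carry $e_k$, $e_i+e_j$ and $\mathbf 1:=e_1+e_2+e_3$, where $\{i,j,k\}=\{1,2,3\}$. If the labelling minimizes the mass, then moving $q$ gives
\[
\|e_k\|u_1+\|e_i+e_j\|u_2+\|\mathbf 1\|u_3=0,\qquad\text{hence}\qquad\|\mathbf 1\|=c\,\|e_i+e_j\|.
\]
Rotating $T$ about the vertical axis gives three solutions, one for each pair $\{i,j\}$. If all three labellings minimized the mass, we would get
\[
2\|\mathbf 1\|\le\sum_{i<j}\|e_i+e_j\|=\frac3c\|\mathbf 1\|<2\|\mathbf 1\|,
\]
which is a contradiction.
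\end{proof}

\begin{thebibliography}{99}

\bibitem{AA}
{\sc Allard, W.~K., and Almgren, F.~J.}
The structure of stationary one dimensional varifolds with positive density.
{\em Invent. Math. 34\/} (1976), 83--97.

\bibitem{Bon}
{\sc Bonafini, M.}
Convex relaxation and variational approximation of the Steiner problem: theory and numerics.
{\em Geom. Flows 3\/} (2018), 19--27.

\bibitem{BO}
{\sc Bonafini, M., and Oudet, \'E.}
A convex approach to the Gilbert--Steiner problem.
arXiv:1810.05417.

\bibitem{Bosch}
{\sc Bosch, H.}
A partial $\epsilon$-regularity theorem for integral stationary geodesic networks in $\R^n$.
arXiv:2607.23872.

\bibitem{BW}
{\sc Brancolini, A., and Wirth, B.}
General transport problems with branched minimizers as functionals of 1-currents with prescribed boundary.
{\em Calc. Var. Partial Differential Equations 57\/} (2018).

\bibitem{CMMPT}
{\sc Carioni, M., Marchese, A., Massaccesi, A., Pluda, A., and Tione, R.}
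The oriented mailing problem and its convex relaxation.
arXiv:1904.08246.

\bibitem{CP}
{\sc Carioni, M., and Pluda, A.}
Calibrations for minimal networks in a covering space setting.
arXiv:1707.01448.

\bibitem{Fe}
{\sc Federer, H.}
{\em Geometric measure theory}.
Springer, New York, 1969.

\bibitem{Feige}
{\sc Feige, U.}
On maximizing welfare when utility functions are subadditive.
{\em SIAM J. Comput. 39\/} (2009), 122--142.

\bibitem{FGKN}
{\sc Frolov et al.}
Preprint on geodesic nets in the Euclidean plane, 2026.
Quoted from \cite{Bosch}, where it appears as [FGKN26].

\bibitem{Gil}
{\sc Gilbert, E.~N.}
Minimum cost communication networks.
{\em Bell System Tech. J. 46\/} (1967), 2209--2227.

\bibitem{LSW}
{\sc Lohmann, J., Schmitzer, B., and Wirth, B.}
Formulas for the $h$-mass on $1$-currents with coefficients in $\R^m$.
arXiv:2407.10158.

\bibitem{MM1}
{\sc Marchese, A., and Massaccesi, A.}
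The Steiner tree problem revisited through rectifiable $G$-currents.
{\em Adv. Calc. Var. 9\/} (2016), 19--39.

\bibitem{MM2}
{\sc Marchese, A., and Massaccesi, A.}
An optimal irrigation network with infinitely many branching points.
{\em ESAIM Control Optim. Calc. Var. 22\/} (2016), 543--561.

\bibitem{MMST}
{\sc Marchese, A., Massaccesi, A., Stuvard, S., and Tione, R.}
A multi-material transport problem with arbitrary marginals.
arXiv:1807.10969.

\bibitem{MMT}
{\sc Marchese, A., Massaccesi, A., and Tione, R.}
A multi-material transport problem and its convex relaxation via rectifiable $G$-currents.
arXiv:1712.08942.

\bibitem{NP}
{\sc Nabutovsky, A., and Parsch, F.}
Geodesic nets: some examples and open problems.
arXiv:1904.00483.

\bibitem{PP}
{\sc Pluda, A., and Pozzetta, M.}
Minimizing properties of networks via global and local calibrations.
arXiv:2206.11034.

\bibitem{Si}
{\sc Simon, L.}
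{\em Lectures on geometric measure theory}.
Centre for Mathematical Analysis, Australian National University, Canberra, 1983.

\bibitem{Xia}
{\sc Xia, Q.}
Optimal paths related to transport problems.
{\em Commun. Contemp. Math. 5\/} (2003), 251--279.

\end{thebibliography}
\end{document}
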